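\documentclass[oneside,a4paper,12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Orders with two rational monogenizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bhargava, Evertse, Gy\H{o}ry, Remete and
Swaminathan that, for a fixed number field of degree at least five,
only finitely many Hermite equivalence classes of polynomials split
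into several~$\GL_2(\Z)$-classes. This was known when the Galois group
is~$5$-transitive. We show that such a field has only finitely many
orders with more than one rational monogenization, unless it is a
sextic field~$\Q(\sqrt{-3},\theta)$ with~$\theta^3\pm\theta\in\Z$.
Those fields have infinitely many, and we describe all but finitely
many of them. The main Diophantine tool is the bound of Corvaja and
Zannier for greatest common divisors.
\end{abstract}
\maketitle

Let~$K$ be a number field of degree~$n$. For a generator~$\alpha$
of~$K$, put
$$
M_\alpha=\Z+\Z\alpha+\dots+\Z\alpha^{n-1},\qquad
\Z_\alpha=\{\xi\in K\mid \xi M_\alpha\subset M_\alpha\}.
$$
The order~$\Z_\alpha$ is the invariant ring of the primitive minimal
polynomial of~$\alpha$, and it equals~$\Z[\alpha]$ when~$\alpha$ is
integral. Two generators are \emph{equivalent} if they are related by
a M\"obius transformation with matrix in~$\GL_2(\Z)$. Equivalent
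generators give the same order, and an equivalence class of generators
with~$\Z_\alpha=\mathcal O$ is called a \emph{rational monogenization}
of~$\mathcal O$. By a theorem of Birch and Merriman~\cite{BM}, an
order has only finitely many rational monogenizations.

How many there are for a typical order~$\Z_\alpha$ of a fixed field
depends on the degree. A cubic order has at most one. Some quartic
fields have infinitely many orders with two~\cite{BEG}, but none has
infinitely many orders with three~\cite{Ev}; see also~\cite{AS}. For
degree at least five, the known results need a highly transitive
Galois group. B\'erczes, Evertse and Gy\H{o}ry~\cite{BEG} showed that
if the Galois group of the normal closure of~$K$ is~$4$-transitive,
then, apart from finitely many orders, $\Z[\alpha]=\Z[\beta]$
forces~$\alpha$ and~$\beta$ to be equivalent. Evertse~\cite{Ev} proved
the same for the equation~$\Z_\alpha=\Z_\beta$ when the group
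is~$5$-transitive, and left open whether a hypothesis on the group is
needed. His theorem gives the~$5$-transitive case of a conjecture of
Bhargava, Evertse, Gy\H{o}ry, Remete and
Swaminathan~\cite[Conj.~4.2]{BEGRS} on Hermite equivalence.

In this paper all fields of degree at least five are treated. If the
degree is not six, no hypothesis on the Galois group is needed
(Theorem~\ref{main}). In degree six there is exactly one family of
exceptions, coming from the identity
$$
\Z[\omega\theta]=\Z[\omega^2\theta]
\quad\mbox{for }\omega^2+\omega+1=0\mbox{ and }\theta^3\pm\theta\in\Z
$$
(Theorem~\ref{sextic}). The two generators here have the same minimal
polynomial, so the conjecture of~\cite{BEGRS} holds for every field
(Corollary~\ref{hermite}). Like their predecessors, these results are
ineffective.

The starting point, taken from~\cite{BEG} and~\cite{Ev}, is that the
cross-ratios of the conjugates of~$\alpha$ and of~$\beta$ differ by
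units. In those papers multiple transitivity is used to deal with the
vanishing subsums of a unit equation. Here we factorize the
differences of the units instead. A bound for greatest common divisors
then shows that the units grow in only one direction, and this reduces
the problem to the combinatorics of two trees, for which simple
transitivity is enough.

Throughout, $n\ge5$, $L$ is the normal closure of~$K$, and~$\Omega$ is
the set of embeddings of~$K$ in~$L$. The image of~$\xi\in K$
under~$i\in\Omega$ is written~$\xi_i$. The Galois group~$G$ of~$L$
acts transitively on~$\Omega$, with~$\sigma(\xi_i)=\xi_{\sigma i}$.
Ideals are fractional ideals of~$L$, and~$\hgt$ is the absolute
logarithmic height.

\section{Pairs of generators}

By a \emph{pair} we mean two generators~$\alpha,\beta$ of~$K$
with~$\Z_\alpha=\Z_\beta$. For distinct~$i,j,k,l\in\Omega$, put
$$
\fa_{ij}=\frac{(\alpha_i-\alpha_j)}{(1,\alpha_i)(1,\alpha_j)},\qquad
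u_{ij}=\frac{\beta_i-\beta_j}{\alpha_i-\alpha_j},\qquad
\eps(i,j;k,l)=\frac{u_{ik}u_{jl}}{u_{jk}u_{il}}.
$$
The ideals~$\fa_{ij}$ are integral and depend only on the equivalence
class of~$\alpha$. The discriminant of~$\Z_\alpha$ is that of the
primitive minimal polynomial of~$\alpha$ (see~\cite[\S1]{Ev}), so by
Gauss's lemma it generates~$\prod_{i\ne j}\fa_{ij}$. The
number~$\eps(i,j;k,l)$ is a cross-ratio of the conjugates of~$\beta$
divided by the corresponding cross-ratio for~$\alpha$.

Call a set~$S\subset\Omega$ \emph{flat} if a single M\"obius
transformation sends~$\alpha_i$ to~$\beta_i$ for all~$i\in S$. Every
triple is flat, and~$\{i,j,k,l\}$ is flat exactly
when~$\eps(i,j;k,l)=1$. Two flat sets with three points in common have
a flat union, so each flat set with at least three points lies in a
unique maximal one. By~\cite[Lemmas~2.3 and~2.4]{Ev},
\begin{equation}\label{allflat}
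\Omega\mbox{ is flat}\iff\alpha\mbox{ and }\beta\mbox{ are equivalent}.
\end{equation}

\begin{lemma}\label{local}
Let~$R$ be a valuation ring of~$\overline\Q$ above a rational prime.
There are M\"obius transformations with matrices in~$\GL_2(R)$
sending~$(\alpha_i)$ and~$(\beta_i)$ to
tuples~$a=(a_i)$ and~$b=(b_i)$ in~$R^\Omega$ with~$R[a]=R[b]$.
Moreover
$$
\fa_{ij}R=(a_i-a_j)R=(b_i-b_j)R.
$$
\end{lemma}

\begin{proof}
The residue field is infinite, so the two transformations can be chosen
to make all the~$a_i$ and~$b_i$ integral. Since~$R$ is a flat
$\Z$-module, $\Z_\alpha\otimes R$ is the multiplier ring
of~$M_\alpha\otimes R$ in~$K\otimes_\Z R=\overline\Q{}^{\,\Omega}$. Up
to an invertible factor, $M_\alpha\otimes R$ is the~$R$-span
of~$1,a,\dots,a^{n-1}$. This span is the ring~$R[a]$, which is its own
multiplier ring. Hence~$R[a]=\Z_\alpha\otimes R=R[b]$. In particular
each of~$a,b$ is a polynomial over~$R$ in the other, so~$a_i-a_j$
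and~$b_i-b_j$ divide each other. Finally, the expression
defining~$\fa_{ij}R$ is invariant under~$\GL_2(R)$.
\end{proof}

It follows that every~$\eps(i,j;k,l)$ is a unit, as
in~\cite[\S2]{Ev}, and that~$\alpha$ and~$\beta$ give the same
ideals~$\fa_{ij}$. The next lemma contains all the remaining
information that is needed from the finite places.

\begin{lemma}\label{factor}
Suppose that~$S$ is flat, that~$|S|\ge3$, and that~$S\cup\{p\}$ is not
flat. Then there are distinct units~$x_i$ of~$L$, for~$i\in S$, and an
integral ideal~$\fg$ with the following properties.
\begin{enumerate}
\item[(a)] One M\"obius transformation sends~$\alpha_i$ to~$x_i$
for~$i\in S$ and~$\alpha_p$ to~$\infty$. Another sends~$\beta_i$
to~$x_i$ for~$i\in S$ and~$\beta_p$ to~$0$.
\item[(b)] $x_i/x_j=\eps(i,j;p,l)$ for distinct~$i,j,l\in S$.
\item[(c)] For distinct~$i,j\in S$,
\begin{equation}\label{product}
(x_i-x_j)=\fa_{ij}\,\fg\prod_{l\in S\setminus\{i,j\}}\fa_{pl}.
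\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$\phi$ send~$\alpha_i$ to~$\beta_i$ for~$i\in S$.
Since~$\phi^{-1}(\beta_p)\ne\alpha_p$, some M\"obius transformation
sends these two points to~$0$ and~$\infty$ respectively. Let~$x_i$ be
the image of~$\alpha_i$, scaled so that one of the~$x_i$ is~$1$. This
gives~(a), and~(b) follows on computing cross-ratios. So the~$x_i$ are
units.

It is enough to prove~(c) over each ring~$R$ as in Lemma~\ref{local}.
Write~$b=P(a)$ with~$P\in R[t]$, and let~$s_{ij}$ be the
unit~$(b_i-b_j)/(a_i-a_j)$. For~$i\in S$ we have
$$
b_i=\frac{\mu_1a_i+\mu_2}{\mu_3a_i+\mu_4},
$$
where we may assume that~$\mu_3R+\mu_4R=R$. The
polynomial~$\mu_1t+\mu_2$ is the remainder of~$(\mu_3t+\mu_4)P(t)$ on
division by~$\prod_{i\in S}(t-a_i)$, so
$$
F(t)=(\mu_3t+\mu_4)P(t)-(\mu_1t+\mu_2)=Q(t)\prod_{i\in S}(t-a_i)
$$
with~$Q\in R[t]$. For distinct~$i,j,l\in S$, the second divided
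difference of~$P$ at~$a_i,a_j,a_l$ lies in~$R$ and
equals~$-\mu_3s_{ij}/(\mu_3a_l+\mu_4)$. Thus~$\mu_3a_l+\mu_4$
divides~$\mu_3$, hence also~$\mu_4$, and so is a unit. By~(b),
the~$x_i$ are proportional to the units
$$
y_i=s_{ip}(\mu_3a_i+\mu_4)=\frac{F(a_p)}{a_p-a_i}+\mu_1-\mu_3b_p,
$$
and
$$
y_i-y_j=(a_i-a_j)\,Q(a_p)\prod_{l\in S\setminus\{i,j\}}(a_p-a_l).
$$
This is~\eqref{product}, with~$\fg R=Q(a_p)R$.
\end{proof}

Taking~$|S|=3$ shows that
\begin{equation}\label{divides}
\fa_{ij}\fa_{kl}\ \mbox{ divides }\ \eps(i,j;k,l)-1.
\end{equation}
If~$\alpha$ and~$\beta$ are inequivalent, then by~\eqref{allflat}
every flat set with at least three points admits a point~$p$ as in the
lemma. In particular, any two points lie in a quadruple that is not
flat.

\section{Fields of degree at least five}\label{general}

Theorem~1.1(ii) of~\cite{Ev} has the same conclusion as the following
result, under the assumption that~$G$ is~$5$-transitive on~$\Omega$.

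\begin{theorem}\label{main}
A number field of degree~$n\ge5$ with~$n\ne6$ has only finitely many
orders with more than one rational monogenization.
\end{theorem}

The proof occupies this section and the next. It rests on two
Diophantine results. The first is a standard consequence of lower
bounds for linear forms in logarithms (see~\cite[\S5.4]{BG}). The
second~\cite[Cor.~1]{CZ} depends on the subspace theorem.

\begin{theorem}{\sc[Gelfond, Baker]}\label{baker}
Fix an embedding~$L\subset\mathbb C$ and a number~$\kappa>0$. All but
finitely many units~$z$ of~$L$ satisfy~$\log|z-1|\ge-\kappa\hgt(z)$.
\end{theorem}

\begin{theorem}{\sc[Corvaja \& Zannier]}\label{gcd}
Let~$\kappa>0$. All but finitely many multiplicatively independent
couples~$(y,z)$ of units of~$L$ satisfy
$$
\log N(y-1,z-1)\le\kappa\max\{\hgt(y),\hgt(z)\},
$$
where~$N$ denotes the norm of an ideal.
\end{theorem}

From now until the end of Section~\ref{trees}, \emph{we suppose given
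an infinite sequence of inequivalent pairs whose orders are distinct}.
The degree~$n=6$ is allowed. Let~$H_m$ be the largest height of any of
the units~$\eps(i,j;k,l)$ for the~$m$th pair. By~\eqref{divides}, a
bound on~$H_m$ bounds the discriminant of the order. Only finitely
many orders of~$K$ have a given discriminant, so~$H_m\to\infty$.

Fix a non-principal ultrafilter on the set of indices~$m$. Limits are
taken along the ultrafilter, a statement is said to hold if it holds
for all~$m$ in a member of the ultrafilter, and~$m$ is omitted from
the notation. In this sense each subset of~$\Omega$ is either flat or
not flat.

Let~$E$ be the multiplicative group generated by the finitely many
sequences~$\eps(i,j;k,l)$. For~$z\in E$, and for a sequence~$\fa$ of
non-zero integral ideals, put
$$
\|z\|=\lim\frac{\hgt(z)}{H},\qquad
|\fa|=\lim\frac{\log N\fa}{[L:\Q]H}.
$$
Call~$\fa$ \emph{negligible} if~$|\fa|=0$. The elements with~$\|z\|=0$
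form a subgroup~$E_0$, and~$\Lambda=E/E_0$ is a non-zero free abelian
group of finite rank on which~$G$ acts. The \emph{direction} of an
element of~$E\setminus E_0$ is the line that it spans
in~$\Lambda\otimes\Q$.

\begin{lemma}\label{size}
Let~$y,z\in E\setminus\{1\}$.
\begin{enumerate}
\item[(a)] In every complex embedding,
$\log|z-1|=\log^+|z|+o(H)$. Hence~$|(z-1)|=\|z\|$.
\item[(b)] If~$y-1$ and~$z-1$ have a common divisor that is not
negligible, then~$y$ and~$z$ lie outside~$E_0$ and have the same
direction.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(a) follows from Theorem~\ref{baker} and summation over the
embeddings. In~(b) it shows that~$y,z\notin E_0$. Suppose that their
directions differ. If the~$m$th terms of~$y$ and~$z$ are
multiplicatively independent, then~$(y-1,z-1)$ is negligible by
Theorem~\ref{gcd}. Otherwise they are, up to roots of unity, powers
$t^r$ and~$t^s$ of a unit~$t$ of infinite order, with~$r,s$ coprime;
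here~$t,r,s$ depend on~$m$. We have~$\max\{|r|,|s|\}\to\infty$, since
the directions differ, and so~$\hgt(t)=o(H)$. The ideal~$(y-1,z-1)$
divides~$t^w-1$, where~$w$ is the number of roots of unity in~$L$, so
again it is negligible.
\end{proof}

Put~$h_{ij}=|\fa_{ij}|$. These numbers are invariant under~$G$. In the
setting of Lemma~\ref{factor} the~$x_i$ lie in~$E$,
and~\eqref{product} gives
\begin{equation}\label{degree}
\|x_i/x_j\|=h_{ij}+|\fg|+\sum_{l\in S\setminus\{i,j\}}h_{pl}.
\end{equation}

\begin{proposition}\label{rankone}
The group~$\Lambda$ has rank one.
\end{proposition}

\begin{proof}
Form a graph on~$\Omega$ by joining~$i$ and~$j$ when~$h_{ij}>0$. It is
regular, since~$G$ is transitive. By~\eqref{divides} and
Lemma~\ref{size}(b), each edge~$ij$ has a well-defined direction,
namely that of any~$z\in E\setminus\{1\}$ for which~$\fa_{ij}$
divides~$z-1$. By~\eqref{divides} again,
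\begin{equation}\label{disjoint}
\mbox{disjoint edges with different directions form a flat quadruple.}
\end{equation}

The directions of the edges span~$\Lambda\otimes\Q$. Indeed, $E$ is
generated by the ratios~$x_i/x_j$ arising from Lemma~\ref{factor}
with~$|S|=3$. If~$|\fg|=0$, then by~\eqref{degree} each such ratio
outside~$E_0$ has the direction of an edge. If~$|\fg|>0$, the three
ratios have a common direction. One of their three norms is then the
sum of the other two, so it exceeds~$|\fg|$, and~\eqref{degree} again
gives an edge with that direction.

Suppose that~$\Lambda$ has rank at least two, and assume first that
there are disjoint edges~$ab$ and~$cd$ with different directions.
Let~$S$ be the maximal flat set containing them, take~$p\notin S$, and
regard the~$x_i$ as points of~$\Lambda\otimes\Q$. They are not
collinear, and~$|\fg|=0$ by Lemma~\ref{size}(b). If~$pl$ is an edge
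with~$l\in S$, then by~\eqref{product} the points~$x_i$ with~$i\ne l$
are distinct and collinear. As~$|S|\ge4$, there is at most one
such~$l$. If there is one, then~\eqref{degree} shows that~$l$ is
joined to all other points of~$S$, in distinct directions. If there is
none, it shows that any three non-collinear points form a triangle in
the graph. In both cases~$S$ contains three mutually adjacent edges
with distinct directions, so the graph has degree at least two.

Now~$p$ has at most one neighbour in~$S$, so it has a
neighbour~$q\notin S$. Two of the three edges, say~$ij$ and~$jk$,
differ in direction from~$pq$. By~\eqref{disjoint}, $\{i,j,p,q\}$
and~$\{j,k,p,q\}$ are flat. Their union is flat and has three points
in~$S$, contradicting~$p\notin S$.

Thus disjoint edges always have the same direction, and there are
edges~$ab$ and~$ac$ with different directions. The degree is again at
least two, and every edge meets~$\{a,b,c\}$. Take two further
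points~$d$ and~$d'$. Each has at least two neighbours among~$a,b,c$,
so we may assume that~$db$ is an edge. It has the direction of~$ac$.
An edge~$d'c$ would have the direction of~$ab$ and be disjoint
from~$db$, so there is no such edge. Hence the neighbours of~$d'$ are
exactly~$a$ and~$b$, while~$a$ has the three neighbours~$b,c,d'$. This
contradicts regularity.
\end{proof}

\section{Two trees}\label{trees}

By Proposition~\ref{rankone}, we can choose an
embedding~$L\subset\mathbb C$ and a constant~$C>0$ so that
$$
v(z)=-C\lim\frac{\log|z|}{H}
$$
satisfies~$|v(z)|=\|z\|$ on~$E$. Lemma~\ref{size}(a) has two
consequences. The first is that~$v(y-z)=\min\{v(y),v(z)\}$ for
distinct~$y,z\in E$. The second is that, for~$y,z\in E$,
\begin{equation}\label{equal}
v(y)=v(z),\quad y\equiv z\bmod\fa,\quad|\fa|>0\quad\implies\quad y=z.
\end{equation}

The function~$v$ obeys the ultrametric inequality. By
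Lemma~\ref{factor}(a), it is finite on all cross-ratios of
the~$\alpha_i$ and of the~$\beta_i$. The points~$\alpha_i$ therefore
span a metric tree with~$n$ infinite legs, in the usual way for points
on a line over a valued field (see~\cite[\S4.3]{MS}). Remove the legs,
and mark by~$i$ the point where the~$i$th leg was attached. This
leaves a finite metric tree~$T$ marked by~$\Omega$, in which each leaf
carries at least two marks. Its vertices are its marked points and
branch points, and its metric is written~$\rho$. The~$\beta_i$ give a
tree~$T'$ with metric~$\rho'$ in the same way.

A quadruple has the \emph{split}~$ij|kl$ \emph{of length}~$t\ge0$
in~$T$ if
\begin{equation}\label{fourpoint}
\rho(i,k)+\rho(j,l)=\rho(i,l)+\rho(j,k)=\rho(i,j)+\rho(k,l)+2t.
\end{equation}
For~$t>0$ this says that the paths~$[i,j]$ and~$[k,l]$ are at
distance~$t$, or equivalently that~$v$ takes the value~$t$ on
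$$
\frac{(\alpha_i-\alpha_j)(\alpha_k-\alpha_l)}
{(\alpha_i-\alpha_k)(\alpha_j-\alpha_l)}.
$$
If~$t=0$ the quadruple is \emph{unsplit}; a split whose length is not
mentioned is understood to have positive length. The splits and their
lengths determine the marked tree.

In the setting of Lemma~\ref{factor}, put~$e_i=v(x_i)$, so that the
left-hand side of~\eqref{degree} is~$|e_i-e_j|$. Part~(a) of that
lemma gives the following rules.
\begin{enumerate}
\item[(S1)] If~$e_i\le e_j\le e_k\le e_l$, then~$\{i,j,k,l\}$ has the
split~$ij|kl$ of length~$e_k-e_j$ in both trees.
\item[(S2)] If~$e_i\le e_j\le e_k$, then~$\{p,i,j,k\}$ has the
split~$pi|jk$ of length~$e_j-e_i$ in~$T$, and the split~$ij|kp$ of
length~$e_k-e_j$ in~$T'$.
\end{enumerate}
Every flat quadruple is covered by~(S1), and every other quadruple
by~(S2). From~(S2) and~\eqref{degree} we obtain two more rules.
\begin{enumerate}
\item[(S3)] A quadruple with the same split in both trees is flat.
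\item[(S4)] If a quadruple has the split~$ij|kl$ in one tree and is
unsplit in the other, then~$h_{ij}=h_{kl}=0$.
\end{enumerate}

Each~$\sigma\in G$ acts on~$\Lambda$ by a sign, and both signs occur
because units have norm~$\pm1$. By~(S1) and~(S2), the permutation
of~$\Omega$ induced by~$\sigma$ preserves both marked trees if the
sign is~$+1$, and interchanges them if it is~$-1$. Since~$v$ does not
vanish on~$E$, neither tree is a point. Put~$D=\rho+\rho'$; this
function is invariant under~$G$.

\begin{lemma}\label{nu}
There is a constant~$\nu>0$ with~$h_{ij}=\frac12D(i,j)-\nu$ for
all~$i\ne j$. In particular, $D(i,j)\ge2\nu$.
\end{lemma}

\begin{proof}
Consider the three ways of dividing a quadruple into two couples. In
case~(S2), take them in the order~$pi|jk$, $pj|ik$, $pk|ij$.
By~\eqref{degree} and~\eqref{fourpoint}, the sums of~$h$ and the sums
of~$\frac12D$ over the couples both equal
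$$
e_k-e_j,\qquad e_k-e_i,\qquad e_j-e_i
$$
up to an additive constant. In case~(S1) both
equal~$0,\,2(e_k-e_j),\,2(e_k-e_j)$ up to a constant.
So~$f_{ij}=\frac12D(i,j)-h_{ij}$
satisfies~$f_{ik}+f_{jl}=f_{il}+f_{jk}$, which means
that~$f_{ik}-f_{jk}$ is independent of~$k$. By transitivity the
sums~$\sum_{k\ne i}f_{ik}$ are all equal. Hence~$f_{ik}=f_{jk}$,
and~$f$ is a constant~$\nu$.

Suppose that~$\nu\le0$. In case~(S2) we have
$$
h_{pi}+h_{jk}\le e_k-e_j\le\tfrac12\bigl(\rho'(p,i)+\rho'(j,k)\bigr),
$$
so~$\rho(p,i)=\rho(j,k)=0$. Cut~$T$ at an interior point of an edge.
One side carries at least three marks. Any three of these, together
with any mark on the other side, must then form a flat quadruple. It
follows that~$\Omega$ is flat, contrary to~\eqref{allflat}.
\end{proof}

The set~$X$ of marks at a leaf of~$T$ will be called a
\emph{$T$-end}. The other vertex of the edge at this leaf is the
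\emph{root} of~$X$, and~$\lambda(X)$ is the length of that edge. The
same terms are used for~$T'$. By Lemma~\ref{nu}, a~$T$-end and
a~$T'$-end have at most one point in common. By transitivity, every
point of~$\Omega$ lies in an end of at least one tree.

\begin{lemma}\label{ends}
Let~$X$ be a~$T$-end and~$X'$ a~$T'$-end disjoint from it. Take
distinct~$a,b\in X$ and distinct~$c,d\in X'$.
\begin{enumerate}
\item[(a)] The set~$X\cup X'$ is a maximal flat set. For
any~$p$ outside it, $e_c$ and~$e_d$ are less than~$e_a$ and~$e_b$.
\item[(b)] $\lambda(X)=\lambda(X')$. The root of~$X$ lies on~$[c,d]$
in~$T$, and the root of~$X'$ lies on~$[a,b]$ in~$T'$.
\item[(c)] Let~$p\notin X\cup X'$ be at distance~$\pi$ from~$[c,d]$
in~$T$, and at distance~$\pi'$ from~$[a,b]$ in~$T'$. Let~$\fg$ be the
ideal attached to~$\{a,b,c,d\}$ and~$p$. Then
\begin{equation}\label{key}
\nu=\lambda(X)+\pi+\pi'+h_{ab}+h_{cd}+|\fg|.
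\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For every choice of~$a,b,c,d$ the split~$ab|cd$ occurs in both trees,
so~$X\cup X'$ is flat by~(S3). Let~$S$ be the maximal flat set
containing it, and take any~$p\notin S$. The split~$ab|cp$ occurs
in~$T$, so~$e_c<e_a,e_b$ by~(S2), and the same holds for~$e_d$.

Suppose that~$y\in S\setminus(X\cup X')$. The splits~$ab|cy$ in~$T$
and~$cd|ay$ in~$T'$ show, by~(S1), that~$e_c<e_y<e_a$. This holds for
all~$a\in X$, $c\in X'$ and~$p\notin S$. The point~$y$ lies in some
end~$Y$, and by symmetry we may assume that~$Y$ is a~$T$-end.
Take~$y'\in Y\setminus\{y\}$ and~$c\in X'\setminus Y$.
Then~$yy'|ac$ is a split in~$T$. This contradicts~(S1) if~$y'\in S$,
and contradicts~(S2) with~$p=y'$ otherwise. So~(a) holds.

Three points of~$X'$ and one of~$X$ are unsplit in~$T'$. By~(S1), at
most one point of~$X'$ therefore has~$e_i$ below the maximum~$e^-$
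over~$X'$. Likewise at most one point of~$X$ has~$e_i$ above the
minimum~$e^+$ over~$X$. Put~$\ell=e^+-e^-$. By~(S1), the leaf
carrying~$X$ is at distance~$\ell$ from~$[c,d]$ for all choices
of~$c,d$; in particular~$\ell$ does not depend on~$p$. By~(S2), the
leaf is also at distance~$\ell$ from~$[p,d]$ when~$e_d=e^-$. So the
paths from this leaf to all the other marks have a common initial
segment of length exactly~$\ell$, ending on~$[c,d]$. The same argument
applies in~$T'$, proving~(b).

For~(c), Lemma~\ref{nu} and the equality~$\rho'(c,d)=0$ give
$$
h_{pc}+h_{pd}-h_{cd}=\pi+\rho'(p,c)-\nu.
$$
Rule~(S2) for~$\{p,a,b,c\}$ in~$T'$
gives~$\rho'(p,c)=\ell+|e_a-e_b|+\pi'$, and~\eqref{degree}
gives~$|e_a-e_b|=h_{ab}+|\fg|+h_{pc}+h_{pd}$. Together these
yield~\eqref{key}.
\end{proof}

A few small configurations cannot be excluded by lengths alone, and
need the ideals themselves. Write~$\fa\approx\fb$ if~$\fa\fn=\fb\fn'$
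for negligible~$\fn$ and~$\fn'$; in that case~$\fa$, $\fb$ and their
greatest common divisor all have the same size. Multiplying~$H$ by a
constant rescales all lengths and sizes together, and we use this
freely. A \emph{unit star} is a tree consisting of edges of length~$1$
with a common centre, with all marks at the leaves.

\begin{lemma}\label{five}
Suppose that~$T$ and~$T'$ are unit stars and that~$\nu=1$. Let five
points be divided by the~$T$-ends as~$\{a,b\},\{d,p\},\{c\}$, and by
the~$T'$-ends as~$\{c,d\},\{a,p\},\{b\}$. Then Lemma~\ref{factor}
applies to~$S=\{a,b,c,d\}$ and~$p$. There are~$z\in E$ with~$v(z)=1$
and a primitive cube root of unity~$\omega\in E$ such that, with the
scaling~$x_b=1$,
$$
(x_a,x_b,x_c,x_d)=(z,\,1,\,\omega z^{-1},\,z^{-2}).
$$
Moreover~$\fa_{bd}\approx(z+1)$, $\fa_{ac}\approx(\omega z+1)$
and~$\fa_{ad}\approx\fa_{bc}$.
\end{lemma}

\begin{proof}
The set~$S$ is flat by~(S3), while~$\{p,a,b,c\}$ has different splits
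in the two trees. Applying~(S2) to~$\{p,a,b,c\}$ and~$\{p,b,c,d\}$
shows that
$$
e_a-e_b=e_b-e_c=e_c-e_d=1.
$$
By Lemma~\ref{nu} we have~$h_{ab}=h_{cd}=h_{pa}=h_{pd}=0$, and~$h=1$
on the other six couples. So~$|\fg|=0$ by~\eqref{degree}.

Put~$z=x_a/x_b$ and~$y=x_c/x_d$. By~\eqref{product},
$(z-1)=\fa_{pc}\fn$ and~$(y-1)=\fa_{pb}\fn'$ with~$\fn,\fn'$
negligible. The units~$x_a,x_b,x_d$ are congruent modulo~$\fa_{pc}$,
so~$x_b/x_d=z^2$ by~\eqref{equal}. Similarly~$x_a/x_c=y^2$.
Thus~$z^3=x_a/x_d=y^3$, and~$y=\omega z$ with~$\omega^3=1$.

Since~$\fa_{pb}\fa_{pc}$ divides~$z^3-1$, the ideal~$\fa_{pb}$
divides~$\fn(z^2+z+1)$. If~$\omega=1$, then~$z\equiv1\bmod\fa_{pb}$,
so~$\fa_{pb}$ divides~$3\fn$, which is impossible. Hence~$\omega$ is
primitive. Substituting in~\eqref{product} now gives the stated
relations, with~$\fa_{ad}\approx(\omega^2z-1)\approx\fa_{bc}$.
\end{proof}

\begin{proposition}\label{hexagon}
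We have~$n=6$. After rescaling, $T$ and~$T'$ are unit stars
and~$\nu=1$. The set~$\Omega$ can be identified with~$\Z/6\Z$ so that
the~$T$-ends are~$\{1,2\},\{3,4\},\{5,6\}$ and the~$T'$-ends
are~$\{2,3\},\{4,5\},\{6,1\}$.
\end{proposition}

\begin{proof}
By transitivity, either every point lies in an end of exactly one
tree, or every point lies in an end of each.

Suppose that the first alternative holds. Then Lemma~\ref{ends}
applies to every~$T$-end and every~$T'$-end, so all ends have the same
length~$\ell$. Taking~$p$ in a second~$T$-end in~\eqref{key}
gives~$\nu\ge2\ell$. Let~$T_0$ be the convex hull of the roots in~$T$,
which contains all marks outside the~$T$-ends. By
Lemma~\ref{ends}(b), $T_0=[c,d]$ for any two points~$c,d$ of
any~$T'$-end. The same applies to the hull~$T_0'$ of the roots
in~$T'$. Choose ends~$X$ and~$X'$ whose roots are endpoints of~$T_0$
and~$T_0'$. Then some~$c\in X'$ marks the root of~$X$, and
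some~$a\in X$ marks the root of~$X'$. So~$D(a,c)=2\ell<2\nu$,
contradicting Lemma~\ref{nu}.

Hence the ends of each tree partition~$\Omega$. Let~$r$ be the number
of ends of each tree; since~$n\le r^2$, we have~$r\ge3$. Notice that
\begin{equation}\label{bigend}
D(a,b)=2\nu\mbox{ for distinct }a,b
\mbox{ in an end with at least three points.}
\end{equation}
To see this, take a third point~$c$ of that end, take~$p\ne c$ in the
end of the other tree that contains~$c$, and apply~(S4)
to~$\{a,b,c,p\}$.

Suppose next that every~$T$-end meets every~$T'$-end. Then~$\Omega$ is
an~$r\times r$ array whose rows are the~$T$-ends and whose columns are
the~$T'$-ends. By~\eqref{bigend}, any two leaves of either tree are at
distance~$2\nu$. We may therefore assume that both trees are unit
stars and that~$\nu=1$. If~$r\ge4$, take~$a,b$ in one row and~$c,d$ in
two further rows, with all four in different columns. Then~(S4)
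gives~$h_{cd}=0$, whereas Lemma~\ref{nu} gives~$h_{cd}=1$. If~$r=3$,
take
$$
a=(1,1),\quad b=(1,2),\quad c=(2,3),\quad d=(3,3).
$$
Lemma~\ref{five} with~$p=(3,1)$ gives~$\fa_{bd}\approx(z+1)$
and~$\fa_{ac}\approx(\omega z+1)$. With~$p=(2,1)$, and with~$c$
and~$d$ interchanged, it gives~$\fa_{ac}\approx\fa_{bd}$. This is
impossible, because~$(z+1,\omega z+1)$ divides~$\omega-1$.

So there are disjoint ends~$X$ and~$X'$ as in Lemma~\ref{ends}. Any
such ends have two points each. Indeed, if~$X'$ contained three
points~$c,d,d'$, then by~\eqref{bigend} the distance from~$d'$
to~$[c,d]$ in~$T$ would be~$\nu$. Another point~$p$ of the~$T$-end
of~$d'$ would then violate~\eqref{key}. It follows that \emph{all}
ends have two points. Otherwise each tree would have a larger end,
these two ends would meet, and by transitivity both ends of every
point would be larger. Thus~$n=2r$.

Assume that~$r\ge4$. For each~$T'$-end~$\{c,d\}$, the path~$[c,d]$
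in~$T$ contains every root, by Lemma~\ref{ends}(b). So~$T_0$ is the
segment joining the roots of the~$T$-ends of~$c$ and~$d$. As~$c$ is
arbitrary, every root is an endpoint of~$T_0$, and there are at most
two roots.

If there is one root, regard the~$T'$-ends as the edges of a
$2$-regular loopless multigraph on the~$T$-ends. Since~$r\ge4$, it has
two disjoint edges~$\{c,d\}$ and~$\{a,p\}$. Applying~\eqref{key} to
the~$T$-end~$X$ of~$a$ gives
$$
\nu\ge\lambda(X)+\pi=D(a,p)\ge2\nu,
$$
a contradiction.

Hence each tree has two roots. Say that a point lies \emph{over} the
root of its end. Each end of one tree has one point over each root of
the other tree, so each root carries~$r/2$ ends. If~$r\ge6$, fix
a~$T'$-end~$\{c,d\}$, and take two~$T$-ends~$\{a,b\}$ and~$\{p,q\}$
that lie over the same root as~$c$ but do not contain~$c$. The
quadruple~$\{a,p,c,d\}$ is unsplit in~$T$ and has the split~$ap|cd$
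in~$T'$, so~$h_{ap}=0$ by~(S4).
Likewise~$h_{aq}=h_{bp}=h_{bq}=0$, and therefore
$$
\rho'(a,p)=\rho'(a,q)=\rho'(b,p)=\rho'(b,q).
$$
But the segment~$T_0'$ separates~$a$ from~$b$ and~$p$ from~$q$.
So~$ap|bq$ or~$aq|bp$ is a split in~$T'$, which
contradicts~\eqref{fourpoint}.

Now let~$r=4$. Fix a~$T'$-end~$X'=\{c,d\}$, and let~$X=\{a,b\}$
and~$Y$ be the two~$T$-ends disjoint from it. By
Lemma~\ref{ends}(b) these three ends have the same length,
so~\eqref{key} with~$p\in Y$ reads
\begin{equation}\label{eight}
\nu=2\lambda(X')+\pi'+h_{ab}+h_{cd}+|\fg|.
\end{equation}
Thus every end has length at most~$\nu/2$. For every point~$i$ there
is another point~$j$ lying over the same roots in both trees,
and~$D(i,j)\ge2\nu$. So every end has length exactly~$\nu/2$, and we
may take~$\nu=2$. The last four terms of~\eqref{eight} vanish.
From~$h_{cd}=0$ we see that~$T_0$, and hence~$T_0'$, has length~$2$.
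From~$\pi'=0$ we see that the two points of~$Y$ lie in the~$T'$-ends
of~$a$ and of~$b$.

Choose the notation so that~$c$ lies over the root of~$X$ in~$T$,
$a$ lies over the root of~$X'$ in~$T'$, and~$p\in Y$ lies in
the~$T'$-end of~$b$. Lemma~\ref{nu} gives
$$
(h_{pa},h_{pb},h_{pc},h_{pd})=(2,0,2,1),\qquad
(h_{ac},h_{ad},h_{bc})=(0,1,1).
$$
By~\eqref{degree} and Lemma~\ref{ends}(a), it follows
that~$(e_d,e_c,e_a,e_b)=(0,2,3,6)$ up to a common shift. The
units~$x_a,x_b,x_d$ are congruent modulo~$\fa_{pc}$,
so~$x_b/x_a=x_a/x_d$ by~\eqref{equal}. The units~$x_a,x_b,x_c$ are
congruent modulo~$\fa_{pd}$, and therefore all four are.
With~$y=x_a/x_c$, \eqref{equal} now gives~$x_c/x_d=y^2$
and~$x_b/x_c=y^4$. By~\eqref{product}, $(y^2-1)=\fa_{pa}\fn$
with~$\fn$ negligible, and~$\fa_{pa}\fa_{pd}$ divides~$y^4-1$.
So~$\fa_{pd}$ divides~$\fn(y^2+1)$. Since~$y\equiv1\bmod\fa_{pd}$, it
divides~$2\fn$, contradicting~$h_{pd}=1$.

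The only remaining possibility is~$r=3$. Then~$n=6$, both trees are
stars with three edges, and the ends are the alternate sides of a
hexagon. The group~$G$ acts transitively by symmetries of this
hexagon, so it contains the rotations of order three. Hence all ends
have the same length~$\ell$. Finally~$\nu\ge\ell$ by~\eqref{key},
and~$2\ell=D(1,2)\ge2\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Infinitely many orders with more than one rational monogenization
would give a sequence of pairs as in Section~\ref{general}.
Proposition~\ref{hexagon} would then force~$n=6$.
\end{proof}

\section{Sextic fields}

The hexagon left over by Proposition~\ref{hexagon} does occur. Call a
pair in a sextic field~$K$ \emph{special} if~$\alpha$ is equivalent
to~$\zeta\theta$ and~$\beta$ is equivalent to~$\zeta^2\theta$,
where~$\zeta,\theta\in K$ satisfy
\begin{equation}\label{special}
\zeta^2+\zeta+1=0,\qquad\theta^3+A\theta+B=0,\qquad
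A=\pm1,\quad B\in\Z.
\end{equation}
If~\eqref{special} holds, then~$\theta=-A((\zeta\theta)^3+B)$ lies
in~$\Z[\zeta\theta]$, and hence so
does~$\zeta^2\theta=-\theta-\zeta\theta$. By symmetry,
\begin{equation}\label{sameorder}
\Z[\zeta\theta]=\Z[\zeta^2\theta].
\end{equation}

\begin{theorem}\label{sextic}
Let~$K$ be a sextic field. Apart from finitely many orders, every pair
of inequivalent generators with~$\Z_\alpha=\Z_\beta$ is special. The
field~$K$ has infinitely many orders with more than one rational
monogenization if and only if~$K=\Q(\zeta,\theta)$
with~$\zeta,\theta$ as in~\eqref{special}.
\end{theorem}

\begin{proof}
If the first statement fails, there is a sequence of inequivalent
pairs with distinct orders, none of them special. Label~$\Omega$ as in
Proposition~\ref{hexagon}. Apply Lemma~\ref{five}
to~$(a,b,c,d,p)=(2,1,5,4,3)$, obtaining~$z$ and~$\omega$, and
to~$(1,2,4,5,6)$, obtaining~$z'$ and~$\omega'$. Then
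$$
(z'+1)\approx\fa_{25}\approx(\omega z+1),\qquad
(\omega'z'+1)\approx\fa_{14}\approx(z+1),
$$
so~$z'=\omega z$ and~$\omega'=\omega^2$ by~\eqref{equal}.
Writing~$\sim$ for equivalence of tuples under M\"obius
transformations, we obtain from Lemma~\ref{factor}(a)
\begin{equation}\label{shapes}
\begin{aligned}
(\alpha_1,\alpha_2,\alpha_4,\alpha_5,\alpha_3)
&\sim(1,\,z,\,z^{-2},\,\omega z^{-1},\,\infty),\\
(\alpha_1,\alpha_2,\alpha_4,\alpha_5,\alpha_6)
&\sim(\omega z,\,1,\,\omega z^{-1},\,\omega z^{-2},\,\infty).
\end{aligned}
\end{equation}
The same relations hold for~$\beta$ with~$0$ in place of~$\infty$.
Fix one pair of the sequence for which all of this holds. Then~$z$ is
a unit of~$L$, which we may assume is not a root of unity,
and~$\fa_{35}$ divides~$z-1$ by~\eqref{product}. We show that this
pair is special.

The map~$t\mapsto\omega/(zt)$, applied to both lines
of~\eqref{shapes}, shows that
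\begin{equation}\label{antipode}
(\beta_i)_{i\in\Omega}\sim(\alpha_{i+3})_{i\in\Omega}.
\end{equation}
Define~$\xi_i=\xi_i(z,\omega)$ by
\begin{align*}
\xi_1&=1+z,&\xi_2&=1+\omega z,&\xi_3&=\omega^2+\omega z,\\
\xi_4&=\omega^2+\omega^2z,&\xi_5&=\omega+\omega^2z,&\xi_6&=\omega+z.
\end{align*}
The transformation
$$
t\mapsto z+\frac{(1-z)(z-\omega^2)}{z}\cdot\frac{t-\xi_2}{t-\xi_3}
$$
sends~$(\xi_1,\xi_2,\xi_4,\xi_5,\xi_3)$ to the right-hand side of the
first line of~\eqref{shapes}. We also have the identities
\begin{equation}\label{reflect}
\xi_{3-i}(z,\omega)=\xi_i(\omega z,\omega^2),\qquad
\xi_{2-i}(z,\omega)=z\,\xi_i(z^{-1},\omega).
\end{equation}
The first shows that the~$\xi_i$ satisfy the second line
of~\eqref{shapes} as well. So there is a M\"obius
transformation~$\psi$ over~$L$ with~$\psi(\alpha_i)=\xi_i$ for
all~$i$.

Each~$\sigma\in G$ acts as a symmetry of the hexagon, and the two
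reflections in~\eqref{reflect} generate all such symmetries.
Hence~$(\xi_{\sigma i})_i$ is proportional
to~$(\xi_i(z_\sigma,\omega_\sigma))_i$ for suitable
parameters~$z_\sigma,\omega_\sigma$. On the other hand,
$$
(\xi_{\sigma i})_i\sim(\alpha_{\sigma i})_i
\sim(\xi_i(\sigma z,\sigma\omega))_i.
$$
The parameters~$z,\omega$ are determined by the class of~$(\xi_i)$
under~$\sim$, because~$z$ and~$\omega z$ are the
quotients~$\eps(2,1;3,5)$ and~$\eps(5,4;3,1)$ formed from the
tuples~$(\xi_i)$ and~$(\xi_{i+3})$. So~$\sigma z=z_\sigma$
and~$\sigma\omega=\omega_\sigma$. It follows that~$\sigma(\psi)$ is a
scalar multiple of~$\psi$, so that~$\psi^{-1}(0)$
and~$\psi^{-1}(\infty)$ are rational points. Replacing~$\alpha$ by an
equivalent generator, we may assume that~$\psi(\infty)=\infty$. Then
$$
\alpha_i=s+\gamma\xi_i\qquad\mbox{with }s\in\Q,\ \gamma\in L^\times.
$$

The map~$i\mapsto i+3$ commutes with~$G$, so it comes from an
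automorphism~$\tau$ of~$K$. The ratio~$\xi_{i+3}/\xi_i$
is~$\omega^2$ for odd~$i$ and~$\omega$ for even~$i$.
Hence~$\zeta=(\tau\alpha-s)/(\alpha-s)$ is a primitive cube root of
unity in~$K$, and~$\theta=(\alpha-s)/\zeta$ is fixed by~$\tau$. The
conjugates of~$\theta$ are~$\omega\gamma\xi_i$ for~$i=1,3,5$, from
which
$$
\theta^3+A\theta+B=0,\qquad A=-3\omega^2\gamma^2z,
$$
with~$A,B\in\Q$.

It remains to check integrality. Put~$\fd=((1-\omega)\gamma)$
and~$\fb_i=(1,\alpha_i)$. Since~$\fd^2=(A)$, the ideal~$\fd$ is
invariant under~$G$. Each~$\xi_i-\xi_{i+1}$ is~$1-\omega$ times a
unit, so
$$
\fd\,\fb_i^{-1}\fb_{i+1}^{-1}=\fa_{i,i+1}
$$
is integral. Also~$\fa_{35}=(z-1)\fd\,\fb_3^{-1}\fb_5^{-1}$
divides~$z-1$, so~$\fd^{-1}\fb_3\fb_5$ is integral. By transitivity,
$\fd^{-1}\fb_i\fb_{i+2}$ is integral for all~$i$. These twelve
integral ideals have product~$(1)$, so each equals~$(1)$. Thus
the~$\fb_i$ are all equal to one ideal~$\fb$, and~$\fd=\fb^2$.
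But~$\fd=(\alpha_1-\alpha_2)\subset\fb$ and~$1\in\fb$,
so~$\fb=\fd=(1)$. Therefore~$\alpha$ is integral and~$A=\pm1$. The
number
$$
(1-\omega)s=(1-\omega)\alpha_1-(1-\omega)\gamma\xi_1
$$
is integral, so~$s\in\Z$. Hence~$\theta$ is integral, $B\in\Z$,
and~$\alpha$ is equivalent to~$\zeta\theta$. By~\eqref{antipode}
and~\eqref{sameorder}, the generators~$\beta$ and~$\zeta^2\theta$ have
the same cross-ratios and the same order, so they are equivalent
by~\eqref{allflat}. The pair is thus special. This contradiction
proves the first statement, and with it the `only if' part of the
second.

Conversely, let~$K=\Q(\zeta,\theta)$ be sextic, with~$\zeta,\theta$ as
in~\eqref{special}. Then~$\zeta\theta$ and~$\zeta^2\theta$ form a
pair. They are inequivalent: a rational M\"obius transformation
sending one to the other would agree with~$t\mapsto\zeta t$ at the
three conjugates of~$\zeta\theta$ over~$\Q(\zeta)$, and so would not
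be rational.

The discriminant~$\Delta=-4A^3-27B^2$ of~$\theta$ is negative and
prime to~$3$. On the lattice of integers of trace zero
in~$\Q(\theta)$, consider the integral binary quadratic
form~$q(y)=\frac12\Tr(y^2)$. Its determinant is~$3\Delta$ up to a
rational square. So~$q$ is indefinite, and it does not represent zero
because~$-3\Delta$ is not a square. Such a form takes each of its
non-zero values infinitely often, and~$q(\theta)=-A$. Every~$y$
with~$q(y)=-A$ generates~$\Q(\theta)$ and satisfies~$y^3+Ay+B_y=0$
for some~$B_y\in\Z$. Therefore~$\Z[\zeta y]$ is an order of~$K$ with
at least two rational monogenizations. Its discriminant is divisible
by~$4A^3+27B_y^2$, which is unbounded, so infinitely many orders
arise.
\end{proof}

For example, $K=\Q(\sqrt{-3},\theta)$ with~$\theta^3=\theta+1$ has
infinitely many such orders. The generators in~\eqref{sameorder} are
integral, so Theorems~\ref{main} and~\ref{sextic} also show that these
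sextic fields are exactly the fields of degree at least five for which
the conclusion of B\'erczes, Evertse and Gy\H{o}ry about the
equation~$\Z[\alpha]=\Z[\beta]$ fails.

Finally, let~$\mathcal{PI}(K)$ be the set of primitive irreducible
polynomials in~$\Z[t]$ having a root that generates~$K$. Two such
polynomials are~\emph{$\GL_2(\Z)$-equivalent} if they have equivalent
roots in~$K$. They are \emph{Hermite equivalent} if they have
roots~$\alpha,\beta\in K$ with~$M_\beta=\mu M_\alpha$ for
some~$\mu\in K^\times$. The first relation implies the second
(see~\cite{BEGRS} and~\cite[\S1]{Ev}). The following is
Conjecture~4.2 of~\cite{BEGRS}.

\begin{corollary}\label{hermite}
Let~$K$ be any number field of degree at least five. Only finitely
many Hermite equivalence classes in~$\mathcal{PI}(K)$ split into more
than one~$\GL_2(\Z)$-equivalence class.
\end{corollary}

\begin{proof}
Let~$f$ and~$g$ be Hermite equivalent but not~$\GL_2(\Z)$-equivalent,
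and take roots~$\alpha,\beta$ with~$M_\beta=\mu M_\alpha$.
Then~$\Z_\alpha=\Z_\beta$, and~$\alpha,\beta$ are inequivalent. The
pair is not special, since in a special pair~$\zeta\theta$
and~$\zeta^2\theta$ have the same minimal polynomial. By
Theorems~\ref{main} and~\ref{sextic}, the order~$\Z_\alpha$ lies in a
finite set. By~\cite{BM}, the generator~$\alpha$, and hence~$f$, lies
in one of finitely many~$\GL_2(\Z)$-equivalence classes.
\end{proof}

\begin{thebibliography}{9}

\bibitem{AS}
S.~Akhtari and J.~Shumaker,
\emph{A classification of multiply monogenic quartic orders},
preprint (2026), arXiv:2608.02983.

\bibitem{BEG}
A.~B\'erczes, J.-H.~Evertse and K.~Gy\H{o}ry,
\emph{Multiply monogenic orders},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{12} (2013), 467--497.

\bibitem{BEGRS}
M.~Bhargava, J.-H.~Evertse, K.~Gy\H{o}ry, L.~Remete and
A.~A.~Swaminathan,
\emph{Hermite equivalence of polynomials},
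Acta Arith. \textbf{209} (2023), 17--58; arXiv:2109.02932.

\bibitem{BM}
B.~J.~Birch and J.~R.~Merriman,
\emph{Finiteness theorems for binary forms with given discriminant},
Proc. London Math. Soc. (3) \textbf{24} (1972), 385--394.

\bibitem{BG}
E.~Bombieri and W.~Gubler,
\emph{Heights in Diophantine geometry},
Cambridge University Press, 2006.

\bibitem{CZ}
P.~Corvaja and U.~Zannier,
\emph{A lower bound for the height of a rational function at $S$-unit
points},
Monatsh. Math. \textbf{144} (2005), 203--224.

\bibitem{Ev}
J.-H.~Evertse,
\emph{Orders with few rational monogenizations},
Acta Arith. \textbf{210} (2023), 307--335; arXiv:2301.01552.

\bibitem{MS}
D.~Maclagan and B.~Sturmfels,
\emph{Introduction to tropical geometry},
Graduate Studies in Mathematics 161, American Mathematical Society,
2015.

\end{thebibliography}

\end{document}
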